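\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newcommand{\sF}{\mathcal{F}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rank}{rank}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{fact}[thm]{Fact}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}

\begin{document}

\title[Rational curves tangent to a foliation]{Rational curves tangent to a foliation on a compact K\"ahler manifold}
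\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the theorem of Bogomolov--McQuillan and Kebekus--Sol\'a Conde--Toma to compact K\"ahler manifolds, to distributions that need not be integrable, and to curves on which the distribution has positive degree without being ample. The Harder--Narasimhan slopes along the curve determine a number $d$, and a general point of the curve lies on a subvariety of dimension at least $d$ that is connected by rational curves tangent to the distribution. These rational curves leave a prescribed Zariski neighbourhood of the given curve at most once. The number $d$ is optimal for every splitting type, and the K\"ahler hypothesis cannot be dropped.

The main tool is an extension criterion for finite jets of maps from a ruled surface to a compact K\"ahler manifold.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

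\section{Introduction}

Positivity of a foliation along a curve can force its leaves to contain many rational curves. This principle goes back to Miyaoka \cite{Miy87}. Its best known form is a theorem of Bogomolov and McQuillan \cite{BM16}, which was given a short proof by Kebekus, Sol\'a Conde and Toma \cite[thm.~1]{KST07}. It says that if a foliation on a normal projective variety is regular and ample along a complete curve in the smooth locus, then the leaves that meet the curve are algebraic, and the general one has rationally connected closure.

We prove a version that requires neither projectivity, nor integrability, nor ampleness, and that has a stronger conclusion. The following notation is used throughout.

\begin{notation}\label{not:setup}
Let $X$ be a connected compact K\"ahler manifold of dimension $n$, let $\sF\subset T_X$ be a coherent subsheaf of rank $r$, and let $X^\circ$ be the open set where $\sF$ is a subbundle. We call $\sF$ a \emph{foliation} if it is closed under the Lie bracket. Leaves are always taken in $X^\circ$.

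Let $f:C\to X$ be a holomorphic map from a connected compact Riemann surface such that $C^\circ:=f^{-1}(X^\circ)$ is not empty. Let $\mu_1\ge\dots\ge\mu_r$ be the Harder--Narasimhan slopes of $\sF_C:=f^*\sF/\text{torsion}$, repeated according to rank, and set
$$
d:=\min\{\,0\le i\le r \mid \mu_{i+1}+\dots+\mu_r\le 0\,\}.
$$
Thus $d\ge1$ if and only if $\deg\sF_C>0$, and $d=r$ if and only if $\sF_C$ is ample. More generally, for $1\le q\le r$ we have $d>r-q$ if and only if $\bigwedge^q\sF_C$ is ample.
\end{notation}

\begin{notation}
A closed complex subspace $Z\subset X$ is \emph{admissible} if it does not contain $f(C)$ and its ideal sheaf is stable under $\sF$ near $f(C)$. Examples are subspaces disjoint from $f(C)$, the singular locus of a foliation (see Section~\ref{sec:cors}), and the divisor $D$ when $\sF=T_X(-\log D)$. An \emph{affine line} in $X\setminus Z$ is a holomorphic map $h:\PP^1\to X$ with $h(\CC)\cap Z=\emptyset$.
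\end{notation}

\begin{thm}\label{thm:main}
Assume that $d\ge1$. Let $Z\subset X$ be admissible and let $m\ge2$. For all but finitely many $c\in C^\circ$ there is an irreducible compact subvariety $V\subset X$ through $f(c)$ with the following properties.
\begin{enumerate}
\item At a general point $v\in V$ we have $\dim(\sF_v\cap T_vV)\ge d$.
\item Any $m$ general points of $V$ lie on an affine line $h$ in $V\setminus Z$ that is tangent to $\sF$ and satisfies $h(0)=f(c)$.
\end{enumerate}
In particular, $V$ is bimeromorphic to a rationally connected projective manifold of dimension at least $d$. If $\sF$ is a foliation, then $V\cap X^\circ$ is contained in the leaf through $f(c)$.
\end{thm}

The curve is not assumed to move, and the leaves may be transcendental. Singular or non-complete quasi-projective varieties are covered as long as the curve lies in the smooth locus: compactify, resolve, and put the boundary and the exceptional locus into $Z$.

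The bound in Theorem~\ref{thm:main} cannot be improved for any splitting type.

\begin{thm}\label{thm:sharp}
Let $\mu_1\ge\dots\ge\mu_r$ be integers. There are a projective manifold $X$, a curve $\PP^1\cong C\subset X$, a foliation $\sF$ that is regular along $C$ with $\sF|_C\cong\bigoplus\sO(\mu_i)$, and a closed subset $Z$ disjoint from $C$, with the following property. For very general $c\in C$, the affine lines in $X\setminus Z$ that start at $c$ and are tangent to $\sF$ all lie in one subvariety of dimension $d$.
\end{thm}

We spell out the two extreme cases of Theorem~\ref{thm:main}. The first contains \cite[thm.~1]{KST07}. It shows that the leaf itself, and not only its closure, is connected by affine lines.

\begin{cor}\label{cor:ample}
Assume that $\sF_C$ is ample. Let $Z$ be admissible and let $m\ge2$.
\begin{enumerate}
\item If $\sF$ is a foliation, then for every $c\in C^\circ$ the Zariski closure of the leaf $\mathcal L_c$ through $f(c)$ is a Moishezon variety of dimension $r$. For general $c$, any $m$ general points of $\mathcal L_c$ lie on an affine line $h$ with $h(\CC)\subset\mathcal L_c\setminus Z$.
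\item If $\sF$ and its iterated brackets span $T_X$ at some point of $f(C)$, then $X$ is projective, and any $m$ general points lie on an affine line in $X\setminus Z$ tangent to $\sF$.
\end{enumerate}
\end{cor}

\begin{cor}\label{cor:bb}
If $\deg\sF_C>0$, then every point of $f(C)$ lies on a rational curve. For points of $f(C^\circ)$ this curve can be chosen tangent to $\sF$.
\end{cor}

The results in the literature concern these two cases, or curves that move. For projective $X$ and $\sF=T_X$, Corollary~\ref{cor:bb} is the theorem of Miyaoka and Mori \cite{MM86}; for foliations see \cite{Miy87,SB92}. Guo and Xie \cite{GX26} recently reproved the Miyaoka--Mori theorem with jets, and Chen and Tseng \cite{CT26} adapted their method to obtain affine lines for $\sF=T_X(-\log D)$. All these arguments use either reduction modulo $p$ or the equations of a projective embedding. Campana and P\u aun \cite{CP19} replaced ampleness on a curve by positivity of the minimal slope for a movable class. Ou \cite{Ou25} carried their algebraicity criterion over to K\"ahler manifolds. Together with \cite{CH20}, his work gives a rational curve on every compact K\"ahler manifold whose canonical bundle is not nef.

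Our proof does not yield a degree bound of Miyaoka--Mori type; see Question~\ref{q:degree}.

\subsection{Outline of the paper}

Everything rests on Proposition~\ref{prop:ext}, proved in Section~\ref{sec:ext}. It says that a map to $X$ from a sufficiently thick infinitesimal neighbourhood of the zero section of an ample line bundle comes from a family of rational curves. In Section~\ref{sec:jets} we find a large family of jets tangent to $\sF$ to which this criterion applies. The number $d$ enters there.

Theorem~\ref{thm:main} is deduced in Section~\ref{sec:proof}, and the origin of the ideas used is recorded in Section~\ref{sec:att}. Theorem~\ref{thm:sharp} and the corollaries are proved in Sections~\ref{sec:sharp} and \ref{sec:cors}. Section~\ref{sec:hyp} discusses the remaining hypotheses.

\section{An extension criterion for jets in K\"ahler manifolds}\label{sec:ext}

Fix a K\"ahler class $\omega$ on $X$. After multiplying it by a constant, we may assume that
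\begin{equation}\label{eq:diag}
\omega_1+\omega_2-E_\Delta\ \text{ is nef on the blow-up of the diagonal of } X\times X.
\end{equation}
Here $\omega_1,\omega_2$ are the two pull-backs of $\omega$, and $E_\Delta$ is the exceptional divisor. The \emph{area} of a curve is its $\omega$-degree.

\begin{notation}
Let $B$ be a connected compact Riemann surface and $L$ a line bundle of degree $\delta>0$ on $B$. Let $S=L\cup\Sigma_\infty$ be the ruled surface that compactifies $L$, let $\Sigma$ be the zero section, and let $F$ be $\delta$ times a fixed fibre. Then $\Sigma\equiv\Sigma_\infty+F$ and $\Sigma^2=\Sigma F=\delta$, and the nef cone of $S$ is spanned by $\Sigma$ and $F$.
\end{notation}

\begin{prop}[Extension of jets]\label{prop:ext}
There is a constant $A=A(X,\omega)$ with the following property. Let $e\ge1$ and $k\ge Ae$ be integers, and let $\gamma:k\Sigma\to X$ be a holomorphic map whose restriction to $\Sigma$ has area at most $e\delta$. Then there is a meromorphic map $g:S\dashrightarrow X$ whose restrictions $g_b$ to the fibres satisfy:
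\begin{enumerate}
\item For all but finitely many $b\in B$, the map $g_b$ has area at most $Ae$ and agrees with $\gamma$ on $k\Sigma\cap L_b$.
\item Let $Z\subset X$ be a closed subspace such that $\gamma^{-1}(Z)$ is the preimage of an effective divisor of degree at most $e\delta$ on $B$. Then $g_b(L_b)\cap Z=\emptyset$ for all but finitely many $b$.
\end{enumerate}
\end{prop}

We will find the graph of $g$ by cutting down $S\times X$ one dimension at a time, keeping a high order of contact with the graph of $\gamma$. Since $X$ may have no divisors, we have to cut with nef classes as well.

\subsection{Setup of notation}

Put $M:=S\times X$. For $1\le j\le k$, let $\fa_j\subset\sO_M$ be the ideal of the graph of $\gamma|_{j\Sigma}$. These ideals have the same zero set, a curve $\sigma\cong B$. Around each point of $\sigma$ there are coordinates $w,z,y_1,\dots,y_n$ with
$$
\Sigma\times X=\{z=0\},\qquad \fa_j=(z^j,y_1,\dots,y_n).
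$$
The ideal $\fq_j:=\fa_j+\sO(-jF)$ vanishes at a single point $o\in\sigma$.

Choose a composition $\tilde M\to M$ of blow-ups with smooth centres over $\sigma$, on which all $\fa_j$ and $\fq_j$ become invertible, say $\sO(-E_j)$ and $\sO(-Q_j)$. Let $E$ be the preimage of $\sigma$. We use the same letter for a divisor, its class and their pull-backs. Set
$$
\alpha:=\omega+e(\Sigma+F),\quad D_j:=j\Sigma-E_j,\quad N_j:=\alpha-E_j,\quad R_j:=N_j+j\Sigma=\alpha+D_j .
$$
The class $\alpha$ is K\"ahler on $M$, the classes $\alpha-e\Sigma$ and $\alpha-eF$ are nef, and $D_j$ is an effective divisor.

The product of $Q_j$ with any $(1,1)$-class from $M$ is zero. If a divisor $D$ is supported on $E$, then its product with any two such classes is zero, and $D\Sigma=DF$. Since $\fa_j=\fa_k+\sO(-j\Sigma)$, the effective divisors $D_j$ and $E_k-E_j$ are disjoint. In the same way, $jF-Q_j$ and $E_j-Q_j$ are effective and disjoint. Hence
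\begin{equation}\label{eq:rel}
\Sigma E_j^2=\Sigma E_jE_k,\qquad Q_j^2=Q_jE_j-j\Sigma E_j .
\end{equation}

\begin{defn}[Virtual cycles]
A \emph{virtual $q$-cycle} $\Theta$ consists of a connected compact K\"ahler manifold $Y$ of dimension $q+p$, a holomorphic map $\phi:Y\to\tilde M$, and nef classes $\eta_1,\dots,\eta_p$ on $Y$, where $p\ge0$. Its class is $\phi_*(\eta_1\cdots\eta_p\cap[Y])$, and its \emph{carrier} is $\phi(Y)$. It is \emph{carried by} any set that contains $\phi(Y)$. A class is \emph{nef on $\Theta$} if its pull-back to $Y$ is nef.
\end{defn}

Virtual $0$-cycles have non-negative degree. The product of $\Theta$ with any of the following is the class of a non-negative combination of virtual $(q-1)$-cycles:
\begin{itemize}
\item a class that is nef on $\Theta$;
\item an effective real divisor that does not contain the carrier, in which case the new cycles are carried by the divisor;
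\item a class that is big on a resolution of the carrier.
\end{itemize}
For the second item, resolve the components of the pull-back of the divisor. For the third, Demailly's regularization theorem \cite{Dem92} writes the class, on a further modification, as the sum of a nef class and an effective real divisor. We can replace $Y$ by a blow-up that maps onto this modification.

\begin{lem}\label{lem:pos}
Let $\Theta$ be a virtual $q$-cycle with $q\ge1$.
\begin{enumerate}
\item If $\Theta$ is carried by $D_j$, then $N_j$ and $R_j$ are nef on $\Theta$.
\item If the carrier maps to a point of $M$, then $-E_j$ and $-Q_j$ are nef on $\Theta$.
\item If $\Theta$ is carried by $E$, then $\Sigma(-E_j)^{q-1}\Theta\ge0$ and $N_j^{q-1}R_j\Theta\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The blow-up of $\fa_j$ is locally given by $(z^j:y_1:\dots:y_n)=(s_0:\dots:s_n)$, and $D_j$ is the pull-back of $\{s_0=0\}$. With its reduced structure, this divisor is the blow-up of $B\times X$ along $\sigma$, and $E_j$ restricts to the exceptional divisor. That blow-up is a base change of the blow-up of the diagonal. The claim follows from \eqref{eq:diag} and the bound on the area of $\gamma|_\Sigma$.

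(2) Both line bundles are globally generated relative to $M$.

(3) On $\Theta$, the classes $\Sigma$ and $\alpha$ are positive multiples of the class of a general fibre of $\tilde M\to B$. Such a fibre cuts out cycles that map to a point of $M$. By (2), the numbers $\Sigma(-E_j)^{q-1}\Theta$ and $\alpha N_j^{q-1}\Theta$ are non-negative. If $\Theta$ is carried by $D_j$, the second inequality follows from (1). Otherwise write $R_j=\alpha+D_j$ and apply (1) to $D_j\Theta$.
\end{proof}

\subsection{Multiplicity estimates}

For a virtual $q$-cycle $\Theta$ we set
$$
\deg\Theta:=\alpha^q\Theta,\qquad v_j(\Theta):=Q_j(-Q_j)^{q-1}\Theta,
$$
and, if $q\ge2$,
$$
u_j(\Theta):=\Sigma E_j(-E_j)^{q-2}\Theta,\qquad \theta(\Theta):=\frac{e^2}{k}\,u_k(\Theta).
$$
One should think of $v_j$ as a multiplicity at the point $o$, of $u_j$ as a multiplicity along $\sigma$, and of $\theta$ as a multiplicity along the whole graph of $\gamma$.

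\begin{lem}\label{lem:mult}
Let $\Theta$ be a virtual $q$-cycle with $q\ge2$ that is not carried by $E$. Let $e\le j\le k$ and put $K:=j/e$. Then:
\begin{enumerate}
\item $E_jN_j^{q-2}R_j\Theta\le2K\deg\Theta$.
\item $0\le\theta(\Theta)\le\deg\Theta$. If $\Theta$ is carried by $\Sigma$, then $\theta(\Theta)\le(e/k)\deg\Theta$.
\item $K^2\theta(\Theta)\le v_j(\Theta)\le K^2\theta(\Theta)+4K\deg\Theta$.
\end{enumerate}
\end{lem}

\begin{proof}
We write $u_j$ for $u_j(\Theta)$. It is non-negative by Lemma~\ref{lem:pos}(3), and
$$
\Sigma E_jN_j^{q-2}\Theta=u_j,\qquad \Sigma N_j^{q-1}\Theta=\Sigma\alpha^{q-1}\Theta-u_j .
$$

Suppose first that $\Theta$ is not carried by $\Sigma$. Lemma~\ref{lem:pos}(1) gives $D_jN_j^{q-1}\Theta\ge0$ and $D_k\Sigma N_k^{q-2}\Theta\ge0$. Therefore
\begin{gather*}
E_jN_j^{q-2}R_j\Theta=E_jN_j^{q-1}\Theta+ju_j\le j\Sigma N_j^{q-1}\Theta+ju_j=j\Sigma\alpha^{q-1}\Theta\le K\deg\Theta,\\
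u_k\le k\Sigma^2N_k^{q-2}\Theta=k\Sigma^2\alpha^{q-2}\Theta\le(k/e^2)\deg\Theta .
\end{gather*}
Suppose next that $\Theta$ is carried by $\Sigma$. It is then carried by the strict transform of $\Sigma\times X$, which lies in every $D_j$. So $N_j$ and $R_j$ are nef on $\Theta$. They differ from $\alpha$ and $\alpha+j\Sigma$ by the effective divisor $E_j$. Replacing one factor at a time, we get
\begin{gather*}
E_jN_j^{q-2}R_j\Theta\le\alpha N_j^{q-2}R_j\Theta\le\alpha^{q-1}(\alpha+j\Sigma)\Theta\le(1+K)\deg\Theta,\\
u_k\le\Sigma\alpha^{q-1}\Theta\le(1/e)\deg\Theta .
\end{gather*}
This proves (1) and (2).

The second relation in \eqref{eq:rel} gives $Q_j^3=Q_j^2E_j$, and then
$$
v_j(\Theta)-ju_j=Q_j(-E_j)^{q-1}\Theta=Q_jN_j^{q-2}R_j\Theta .
$$
We have $0\le Q_j\le E_j$. So Lemma~\ref{lem:pos}(3) and part (1) show that
\begin{equation}\label{eq:vu}
0\le v_j(\Theta)-ju_j\le2K\deg\Theta .
\end{equation}

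Now put $\Xi:=E_j-(j/k)E_k$. If a prime divisor has coefficient $a$ in $\Sigma$ and $b\le ka$ in $E_k$, then its coefficient in $\Xi$ is $\min(ja,b)-jb/k$. Hence $0\le\Xi\le E_k$, and $\Xi$ is supported on $D_k$. By the first relation in \eqref{eq:rel},
$$
u_j-(j/k)u_k=\Sigma\,\Xi\,(-E_k)^{q-2}\Theta=\Sigma\,\Xi N_k^{q-2}\Theta\ge0 .
$$
Lemma~\ref{lem:pos}(1), Lemma~\ref{lem:pos}(3) and part (1) give, in this order,
$$
k\Sigma\,\Xi N_k^{q-2}\Theta\le\Xi N_k^{q-2}R_k\Theta\le E_kN_k^{q-2}R_k\Theta\le2(k/e)\deg\Theta .
$$
Thus $0\le ju_j-K^2\theta(\Theta)\le2K\deg\Theta$. Adding \eqref{eq:vu} proves (3).
\end{proof}

\subsection{Currents with a large pole}

\begin{lem}\label{lem:big}
Let $W\subset\tilde M$ be an irreducible subvariety of dimension $p\ge3$ that is not contained in $E$. Let $j=Ke\le k$ with an integer $K\ge1$, and put $\nu:=\frac12K^{-2/3}$. Then $\alpha-\nu Q_j$ is big on a resolution $Y$ of $W$.
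\end{lem}

\begin{proof}
By Lemma~\ref{lem:mult} we have $v_j(W)\le5K^2\deg W$. Since $\nu^p\le K^{-2}/8$, there is $s>\nu$ with $s^pv_j(W)<\deg W$. As $\alpha$ is big on $Y$, it suffices to show that $\alpha-sQ_j$ is pseudo-effective. We use Demailly's method of mass concentration \cite[sect.~6]{Dem93}.

Represent $\alpha$ by a K\"ahler form on $M$. Let $\psi$ be a function on $M$ that is smooth away from $o$ and equals $\log\sum|g_i|^2$ near $o$, where the $g_i$ generate $\fq_j$. On $Y$ we have $dd^c\psi=[Q_j]+\rho$ with a smooth form $\rho$, and $\int_Y\rho^p=-v_j(W)$. Let $\psi_\tau$ be a regularized maximum of $\psi$ and $-\tau$. Let $U\Subset U'$ be the preimages in $Y$ of two small balls around $o$. For large $\tau$, the function $\psi_\tau$ is smooth, is plurisubharmonic on $U'$, and equals $\psi$ outside a fixed compact subset of $U$. By Stokes' theorem,
$$
\int_{U'}(dd^c\psi_\tau)^p=v_j(W)+\int_{U'}\rho^p .
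$$
We take the balls so small that this is less than $s^{-p}\deg W$. There is then a smooth volume form $dV_\tau$ on $Y$ of total mass $\deg W$ with $dV_\tau>s^p(dd^c\psi_\tau)^p$ on $U$.

The form $\alpha$ is semipositive on $Y$ and has positive volume. By \cite[thm.~B]{BEGZ10}, there is a bounded $\alpha$-plurisubharmonic function $\varphi_\tau$ on $Y$ with
$$
(\alpha+dd^c\varphi_\tau)^p=dV_\tau,\qquad\sup\varphi_\tau=0 .
$$
Write $\alpha=dd^c\chi$ on $U'$. For a constant $\kappa$ independent of $\tau$, the inequality
\begin{equation}\label{eq:comp}
\chi+\varphi_\tau\le s\psi_\tau+\kappa
\end{equation}
holds near the boundary of $U$. On the subset of $U$ where it fails, the Bedford--Taylor comparison principle bounds the integral of $dV_\tau$ by that of $s^p(dd^c\psi_\tau)^p$. This subset therefore has measure zero, and \eqref{eq:comp} holds on all of $U$.

Let $\varphi$ be an $L^1$-limit of a subsequence of the $\varphi_\tau$ as $\tau\to\infty$. Then $\varphi\le s\psi+O(1)$, so the current $\alpha+dd^c\varphi-s[Q_j]$ is positive.
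\end{proof}

\subsection{Descent to a surface}

\begin{lem}\label{lem:descent}
Let $0<\varepsilon\le1$, let $K\ge(10/\varepsilon)^3$ be an integer, and assume that $k\ge Ke$. Let $\Theta$ be a virtual $q$-cycle with $q\ge2$, not carried by $E$, such that $\theta(\Theta)>\varepsilon\deg\Theta$. If its carrier has dimension at least $3$, then $q\ge3$, and there is a virtual $(q-1)$-cycle $\Theta'$, not carried by $E$, with $\theta(\Theta')>K^{-1}\deg\Theta'$.
\end{lem}

\begin{proof}
Put $j=Ke$. By Lemma~\ref{lem:big} we can write $(\alpha-\nu Q_j)\Theta=\sum a_i\Theta_i$ with $a_i>0$ and virtual $(q-1)$-cycles $\Theta_i$. Since $\alpha Q_j=0$, we have $\sum a_i\deg\Theta_i=\deg\Theta$ and
$$
\sum a_iv_j(\Theta_i)=\nu\,v_j(\Theta)\ge\nu K^2\theta(\Theta)>5K\deg\Theta .
$$
So one of the $\Theta_i$, say $\Theta'$, satisfies $v_j(\Theta')>5K\deg\Theta'$.

The cycle $\Theta'$ is not carried by $E$. Indeed, if its carrier maps to a point, then $v_j(\Theta')\le0$ by Lemma~\ref{lem:pos}(2). If it maps onto $\sigma$, then $\fa_j$ pulls back to zero, so $Q_j=jF$ on $\Theta'$. In that case $v_j(\Theta')$ is zero for $q\ge3$ and at most $K\deg\Theta'$ for $q=2$.

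Suppose that $q=2$. Then $v_j(\Theta')\le E_j\Theta'\le K\deg\Theta'$. The last inequality follows from $E_j\le j\Sigma$ if $\Theta'$ is not carried by $\Sigma$, and from the nefness of $N_j$ if it is. This is a contradiction. Hence $q\ge3$, and Lemma~\ref{lem:mult}(3) gives $K^2\theta(\Theta')>K\deg\Theta'$.
\end{proof}

\begin{cor}\label{cor:surface}
There are constants $0<\varepsilon\le1$ and $A_0$, depending only on $(X,\omega)$, such that for $k\ge A_0e$ there is an irreducible surface $W\subset\tilde M$, not contained in $E$, with $\theta(W)>\varepsilon\deg W$.
\end{cor}

\begin{proof}
The ideal $\fa_k$ has multiplicity $k$ along $\sigma$. So $\theta(\tilde M)=e^2\delta$, whereas
$$
\deg\tilde M=3\binom{n+2}{2}(\omega^n)\,e^2\delta .
$$
Starting from $\tilde M$, apply Lemma~\ref{lem:descent} $n$ times. This is possible because each cycle obtained has positive degree by Lemma~\ref{lem:mult}(2), so that a $q$-cycle has a carrier of dimension at least $q$. We arrive at a virtual $2$-cycle. One more application of Lemma~\ref{lem:descent} shows that its carrier is a surface $W$. Its class is then a positive multiple of $[W]$.
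\end{proof}

\subsection{Proof of Proposition~\ref{prop:ext}}

Put $A:=\max(A_0,10/\varepsilon)$. Let $W$ be the surface of Corollary~\ref{cor:surface}, let $Y$ be a resolution, and let $\pi:Y\to S$ be the projection. Intersection numbers are computed on $Y$ unless stated otherwise.

\smallskip\noindent\emph{Step 1: the contact is almost maximal.}
By Lemma~\ref{lem:mult}(2), the surface $W$ is not contained in $\Sigma$. So $E_k\le k\Sigma$ on $Y$. Since $\Sigma E_k>0$, we get $\Sigma^2>0$, and $\pi$ is generically finite. Put
$$
x:=\frac{\Sigma E_k}{k\Sigma^2}\in(0,1].
$$
The inequality $\theta(W)>\varepsilon\deg W$ gives
\begin{equation}\label{eq:deg}
\deg W<\frac{e^2x}{\varepsilon}\,\Sigma^2,\qquad\alpha\Sigma\le\frac{\deg W}{e}<\frac e\varepsilon\,\Sigma^2 .
\end{equation}
By the Hodge index theorem, $E_k^2\le k^2x^2\Sigma^2$. With Lemma~\ref{lem:mult}(1) we obtain
$$
k^2x(1-x)\Sigma^2\le k\Sigma E_k-E_k^2\le E_kR_k\le2(k/e)\deg W .
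$$
Hence $1-x\le2e/(\varepsilon k)\le1/5$.

\smallskip\noindent\emph{Step 2: the map $\pi$ is birational.}
Suppose not. Then $Y\times_SY$ has a component other than the diagonal that dominates $S$. A resolution $Y'$ of this component has two generically finite maps to $Y$. They induce two distinct maps $g_1,g_2:Y'\to X$, because $Y\to M$ is generically injective. Let $E',E''$ be the two pull-backs of $E_k$. We may assume that the ideal of the diagonal of $X\times X$ pulls back to $\sO(-\Delta')$ for a divisor $\Delta'$.

Both $g_1$ and $g_2$ agree with $\gamma$ on the subspace $\min(E',E'')$. Therefore
$$
\Delta'\ge\min(E',E'')\ge E'+E''-k\Sigma .
$$
On the other hand, $\Delta'\Sigma\le(g_1^*\omega+g_2^*\omega)\Sigma$ on $Y'$, by \eqref{eq:diag}. Ratios of intersection numbers are preserved by generically finite pull-back. Dividing by $\Sigma^2$ and using \eqref{eq:deg}, we find $(2x-1)k\le2e/\varepsilon$. This contradicts $x\ge4/5$ and $k\ge10e/\varepsilon$.

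So the image of $W$ in $M$ is the graph of a meromorphic map $g:S\dashrightarrow X$.

\smallskip\noindent\emph{Step 3: proof of (1).}
The class $R_k=\alpha+D_k$ is non-negative on every curve of $Y$; for curves in $D_k$ use Lemma~\ref{lem:pos}(1). Let $\Sigma'$ be the strict transform of the zero section, and let $l$ be its coefficient in $E_k$. Then $u_k(W)=l\delta$. If $l<k$, then $\Sigma'\subset D_k$, so that $R_k\Sigma'\ge k\delta$ and
$$
k\,u_k(W)=lk\delta\le E_kR_k\le2(k/e)\deg W .
$$
This says that $\theta(W)\le2(e/k)\deg W$, a contradiction. So $l=k$, which means that $g$ agrees with $\gamma$ over the general point of $B$.

It also means that $D_k$ is $\pi$-exceptional. The class $\pi_*R_k=\pi_*\alpha$ is nef, say $a\Sigma+a'F$ with $a,a'\ge0$. By \eqref{eq:deg} we have $a+a'<e/\varepsilon$. The area of a general $g_b$ is at most $a$, and $a\le Ae$.

\smallskip\noindent\emph{Step 4: proof of (2).}
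If (2) fails, there is an irreducible curve $\Lambda\subset S$, different from $\Sigma$ and $\Sigma_\infty$, that dominates $B$ and is mapped into $Z$. On $S$ we have $0<F\Lambda\le\Sigma\Lambda$. Let $\Lambda'\subset Y$ be the strict transform. By the negativity lemma, $\pi^*\pi_*R_k-R_k$ is an effective exceptional real divisor. Therefore
$$
D_k\Lambda'\le R_k\Lambda'\le(a\Sigma+a'F)\Lambda\le(e/\varepsilon)\,\Sigma\Lambda ,
$$
and so $E_k\Lambda'\ge(k-e/\varepsilon)\,\Sigma\Lambda$.

Consider the normalization of $\Lambda'$. There $g$ agrees with $\gamma$ on the pull-back of $E_k$, and $g$ pulls the ideal of $Z$ back to zero. So the pull-back of $E_k$ is contained in the pull-back of the given divisor on $B$. Hence $E_k\Lambda'\le eF\Lambda\le e\,\Sigma\Lambda$. This is impossible, since $k-e/\varepsilon>e$. \qed

\section{Jets along a curve}\label{sec:jets}

We return to Notation~\ref{not:setup} and assume that $d\ge1$. This section constructs the space of jets tangent to $\sF$ and finds in it a large subvariety that is swept out by line bundles of positive degree.

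\subsection{The space of jets}

Around a point of the graph of $f$ in $C\times X$, choose sections $\partial_1,\dots,\partial_r$ of the pull-back of $\sF$ that induce a frame of $\sF_C$. We take the frame adapted to the Harder--Narasimhan filtration, with $\partial_i$ belonging to the slope $\mu_i$. For $c$ in a small disc and $t=(t_{ij})\in\CC^{rk}$, consider the solution of
$$
\gamma'(z)=\sum_{i=1}^r\sum_{j=1}^kt_{ij}z^{j-1}\,\partial_i\bigl(c,\gamma(z)\bigr),\qquad\gamma(0)=f(c),
$$
modulo $z^{k+1}$. For $c\in C^\circ$, this identifies $\CC^{rk}$ with the set of $k$-jets of germs that start at $f(c)$ and are tangent to $\sF$. Rescaling $z$ acts on $t_{ij}$ with weight $j$. Over $C^\circ$, a second choice of sections gives coordinates
\begin{equation}\label{eq:trans}
t'_{ij}=\sum_lg_{il}\,t_{lj}+\bigl(\text{a polynomial of weight $j$ in variables of weight}<j\bigr),
\end{equation}
where $(g_{il})$ is the transition matrix of $\sF_C$.

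Cover $C$ by finitely many such discs, so that each point of $C\setminus C^\circ$ lies in only one of them. The charts glue to a bundle $J_k\to C$ with a $\CC^*$-action and a universal $k$-jet. The polynomials of weight $\ell$ form a vector bundle $\sA_\ell$ on $C$. By GAGA, $J_k=\Spec\bigoplus\sA_\ell$ is algebraic, and so are the truncation maps $J_k\to J_j$.

\begin{lem}\label{lem:Z}
If $Z$ is admissible, its inverse image under the universal jet is the preimage of the divisor $f^{-1}(Z)\subset C$.
\end{lem}

\begin{proof}
Let $u$ be a vector of local generators of the ideal of $Z$. Since the ideal is stable under the $\partial_i$, the vector $u(\gamma(z))$ satisfies a homogeneous linear differential equation with holomorphic coefficients. It is therefore an invertible matrix times $u(f(c))$.
\end{proof}

\subsection{Heights of cones}

A \emph{cone} is an irreducible closed $\CC^*$-invariant subvariety $Y\subset J_k$ that dominates $C$. Let $p$ be its relative dimension. If $p\ge1$, it defines a $p$-dimensional subvariety $\PP(Y)$ of the projective variety $\Proj\bigoplus\sA_\ell$. Let $\xi$ be the class of $\sO(1)$, which is $\mathbb Q$-Cartier and relatively ample, and let $\Phi$ be the class of a fibre over $C$. We set
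$$
\hgt(Y):=\frac{\xi^p\cdot\PP(Y)}{\xi^{p-1}\Phi\cdot\PP(Y)},
$$
and $\hgt(Y):=0$ if $p=0$. Write $H_k:=1+\frac12+\dots+\frac1k$.

\begin{lem}\label{lem:height}
We have $\hgt(J_k)=-H_k\deg\sF_C$. For every cone $Y$ there are a point $c\in C$ and a set $I$ of indices such that the $t_{ij}$ with $(i,j)\in I$ are algebraically independent on the fibre $Y_c$, and
$$
\hgt(Y)\ge-\sum_{(i,j)\in I}\frac{\mu_i}{j}.
$$
\end{lem}

\begin{proof}
For $p=0$ take $I=\emptyset$, and assume now that $p\ge1$. Let $\sR_\ell$ be the image of $\sA_\ell$ in the coordinate ring of $Y$. For large and divisible $\ell$, asymptotic Riemann--Roch gives
\begin{equation}\label{eq:RR}
\frac{\deg\sR_\ell}{\rank\sR_\ell}=\frac\ell p\,\hgt(Y)+o(\ell).
\end{equation}

Group the variables into blocks according to $j$ and the value of $\mu_i$. Order the blocks by increasing $j$, and for equal $j$ by increasing slope. The multidegree of a monomial is the list of its degrees in the blocks. We order multidegrees lexicographically, starting from the last block. By \eqref{eq:trans}, this defines an increasing filtration of $\sA_\ell$ by subbundles. Its graded pieces are tensor products of symmetric powers of duals of Harder--Narasimhan quotients of $\sF_C$, so they are semistable. The piece containing $\prod t_{ij}^{a_{ij}}$ has slope $-\sum a_{ij}\mu_i$. We call this number the slope of the monomial.

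Choose $c$ so that the countably many maps from the steps of these filtrations to the $\sR_\ell$ have their generic rank at $c$. Refine the order of multidegrees to a monomial order. Call a monomial \emph{standard} if it is not the leading monomial of an element of the ideal of $Y_c$. Each graded piece of the induced filtration of $\sR_\ell$ is a quotient of the corresponding piece of $\sA_\ell$, and its rank is the number of standard monomials of that multidegree. By semistability,
\begin{equation}\label{eq:std}
\deg\sR_\ell\ge\text{the sum of the slopes of the standard monomials of weight }\ell .
\end{equation}

The set of standard monomials is the complement of a monomial ideal. It is thus a finite disjoint union of sets of the form
$$
\{\text{a fixed monomial}\}\cdot\{\text{all monomials in the }t_{ij},\ (i,j)\in I\}.
$$
Divisors of standard monomials are standard. So for each such $I$ the variables are algebraically independent on $Y_c$, and $|I|\le p$. The sets with $|I|<p$ contain a proportion $O(1/\ell)$ of the standard monomials of weight $\ell$. In a set with $|I|=p$, the exponent vectors of weight $\ell$ equidistribute in a simplex. The mean exponent of $t_{ij}$ is therefore $\ell/(pj)+o(\ell)$ for $(i,j)\in I$, and it is bounded otherwise. So the mean slope is $-(\ell/p)\sum_I\mu_i/j+o(\ell)$.

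Comparing with \eqref{eq:RR} and \eqref{eq:std}, we get the inequality for at least one $I$. For $Y=J_k$ all monomials are standard, and \eqref{eq:std} is an equality.
\end{proof}

\subsection{A large cone of positive jets}

\begin{defn}
An \emph{$\eta$-positive family} is a $\CC^*$-equivariant $C$-morphism $L\to J_k$, where $L$ is a line bundle on a smooth connected finite cover $B\to C$ and $\deg L\ge\eta\deg(B/C)$.
\end{defn}

\begin{prop}\label{prop:cone}
Let $\lambda$ and $\beta$ be positive integers. For all large $k$ there are a cone $Y\subset J_k$ and an index $1\le j\le k$ such that:
\begin{enumerate}
\item the union of the images of the $(\lambda/k)$-positive families in $Y$ is Zariski dense in $Y$;
\item the image of $Y$ in $J_j$ has relative dimension greater than $(d-1)j+\beta$ over $C$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\eta:=\lambda/k$. Let $Y$ be a cone of relative dimension $p\ge1$ such that $\xi+2\eta\Phi$ is big on $\PP(Y)$. We claim that $Y$ contains a cone $Y'$ of relative dimension $p-1$ with
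$$
\hgt(Y')\le\hgt(Y)+2\eta .
$$
For $p=1$, bigness means that the right hand side is positive, so the claim holds. For $p\ge2$, take an effective $\mathbb Q$-divisor $G$ on $\PP(Y)$ in the class $\xi+2\eta\Phi$. Then $\xi^{p-1}G\,/\,\xi^{p-2}\Phi G=\hgt(Y)+2\eta$. The vertical components of $G$ contribute positively to the numerator and nothing to the denominator. So one of the horizontal components will do.

Start with $J_k$ and repeat this step as long as possible. We reach a cone $Y$ with
$$
\hgt(Y)\le-H_k\deg\sF_C+2r\lambda ,
$$
such that either $p=0$, or $\xi+2\eta\Phi$ is not big on $\PP(Y)$.

Take $I$ as in Lemma~\ref{lem:height}, and let $s_j$ be the number of its elements of weight $j$. By the definition of $d$, the number $\epsilon:=\mu_d+\dots+\mu_r$ is positive, and hence so is $\mu_d$. The sum of any $s$ of the slopes is at most $\mu_1+\dots+\mu_{d-1}+(s-d+1)\mu_d$. The two bounds for $\hgt(Y)$ therefore give
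$$
\mu_d\sum_{j=1}^k\frac{s_j-d+1}{j}\ \ge\ \epsilon H_k-2r\lambda .
$$
If we had $s_1+\dots+s_j\le(d-1)j+\beta$ for all $j$, then summation by parts would bound the left hand side by $\mu_d\beta$. This is absurd for large $k$. So $s_1+\dots+s_j>(d-1)j+\beta$ for some $j$. The closure of the image of $Y$ in $J_j$ is irreducible and dominates $C$, so all its fibres have the same dimension. This proves (2), and shows that $p\ge1$.

Since $\xi+t\Phi$ is ample for large $t$, the class $\xi+\eta\Phi$ is not pseudo-effective on $\PP(Y)$. By \cite[thm.~0.2]{BDPP13}, applied to a resolution, $\PP(Y)$ has a covering family of curves $\Gamma$ with $(\xi+\eta\Phi)\Gamma<0$. These curves dominate $C$.

Lift such a curve to a rational map from a finite cover $B$ to $Y$, with coordinates $t_{ij}$ not all zero. By \eqref{eq:trans}, the $\mathbb Q$-divisor
$$
\sum_{b\in B}\min_{i,j}\frac{\operatorname{ord}_bt_{ij}}{j}\cdot b
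$$
does not depend on the charts. After a further cover it is integral; let $L$ be its line bundle. Sending the canonical rational section of $L$ to the chosen lift defines an equivariant morphism $L\to Y$. Only the zero section is mapped to $\{t=0\}$, so $\deg L=-\xi\cdot B>\eta\deg(B/C)$. This proves (1).
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We first turn the jets of Proposition~\ref{prop:cone} into affine lines tangent to $\sF$. We then arrange these lines in a family, and obtain $V$ by fixing their values at finitely many points.

\subsection{From jets to affine lines}

\begin{lem}\label{lem:tangent}
There is a constant $A'$ with the following property. Let $h:\PP^1\to X$ have area $a$, with $h(0)\in X^\circ$. If the $k$-jet of $h$ at $0$ is tangent to $\sF$ and $k\ge A'a$, then $h$ is tangent to $\sF$.
\end{lem}

\begin{proof}
Choose a composition $X'\to X$ of blow-ups with smooth centres outside $X^\circ$, such that $(T_X/\sF)|_{X^\circ}$ extends to a locally free quotient $\mathcal Q$ of the pull-back of $T_X$. Subtracting a suitable effective exceptional real divisor from $\omega$ gives a K\"ahler class $\omega'$ on $X'$. The lift $h'$ of $h$ has $\omega'$-degree at most $a$.

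The curvature of a fixed metric on $\mathcal Q$ is bounded above by a multiple of a K\"ahler form. So there is $A'$ such that every invertible subsheaf of $h'^*\mathcal Q$ has degree at most $A'a$. The derivative $T_{\PP^1}\to h'^*\mathcal Q$ vanishes to order $k$ at $0$. If it were non-zero, it would give such a subsheaf of degree $k+2$.
\end{proof}

Choose positive integers $A_1\ge\max(A,AA')$ and $a\ge\max(\deg f^*\omega,\deg f^{-1}(Z))$. Apply Proposition~\ref{prop:cone} with
$$
\lambda:=A_1a,\qquad\beta:=n^2m+n,\qquad k:=A_1e,
$$
where $e$ is large. We obtain a cone $Y$ and an index $j$.

\begin{notation}
Let $\sH$ be the set of pairs $(c,h)$, where $c\in C^\circ$ and $h$ is an affine line in $X\setminus Z$ of area at most $Ae$ that is tangent to $\sF$ and satisfies $h(0)=f(c)$. Taking $k$-jets at $0$ gives a map $\sH\to J_k$.
\end{notation}

\begin{lem}\label{lem:dense}
The image of $\sH$ contains a Zariski dense subset of $Y$.
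\end{lem}

\begin{proof}
Let $L\to Y$ be a $(\lambda/k)$-positive family over $B$. By equivariance it defines a map $\gamma:(k+1)\Sigma\to X$, such that the image of $v\in L$ is the jet $z\mapsto\gamma(zv)$. We have $a\deg(B/C)\le e\deg L$. In view of Lemma~\ref{lem:Z}, both parts of Proposition~\ref{prop:ext} apply. So for all but finitely many $b\in B$ and all $v\in L_b$, this jet is realized by the affine line $z\mapsto g_b(zv)$ in $X\setminus Z$, which has area at most $Ae$. That line is tangent to $\sF$ by Lemma~\ref{lem:tangent}.
\end{proof}

\subsection{A family of affine lines}

A subset of a compact complex space is \emph{constructible} if it is a finite Boolean combination of closed analytic subsets. By Remmert's theorem, holomorphic maps between compact complex spaces send constructible sets to constructible sets.

\begin{fact}[\cite{Fuj78,Lie78}]
The maps $\PP^1\to X$ of area at most $Ae$, identified with their graphs, form a Zariski open subset of a compact complex space of cycles. The evaluation map extends meromorphically.
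\end{fact}

On a resolution of the evaluation map, $\partial/\partial z$ is a meromorphic vector field. So the maps that take jets extend meromorphically as well. It follows that $\sH$ is constructible, and so is its image in a projective compactification of $J_k$. By Lemma~\ref{lem:dense}, this image contains a dense Zariski open subset of $Y$.

Now use Proposition~\ref{prop:cone}(2). For all but finitely many $c$, the fibre $\sH_c$ contains a smooth irreducible Zariski locally closed subset $T$ such that
\begin{equation}\label{eq:rank}
\text{the $j$-jet at $0$, as a map on $T$, has generic rank}>(d-1)j+n^2m+n .
\end{equation}
Fix such $c$ and $T$, and write $h_y$ for the line given by $y\in T$.

\subsection{Construction of the subvariety}

Put $l:=(n+1)m$. For $0\le i\le l$, consider the maps
\begin{align*}
\Psi_i(y,z_1,\dots,z_i)&:=\bigl(z_1,\dots,z_i,h_y(z_1),\dots,h_y(z_i)\bigr),\\
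\Psi_i'(y,z_1,\dots,z_{i+1})&:=\bigl(\Psi_i(y,z_1,\dots,z_i),h_y(z_{i+1})\bigr).
\end{align*}
Choose a point $(y,z_1,\dots,z_{l+1})\in T\times\CC^{l+1}$ at which all these maps, and the map in \eqref{eq:rank}, have maximal rank.

The set of lines in $T$ that agree with $h_y$ at $z_1,\dots,z_i$ is smooth at $y$. Let $T_i$ be its component through $y$, and let $V_i\subset X$ be the closure of the image of $T_i\times\CC$. The $V_i$ form a decreasing sequence of irreducible compact subvarieties through $f(c)$. The evaluation map on $T_i\times\CC$ has constant rank near $(y,z_{i+1})$, so this rank is $\dim V_i$.

For reasons of dimension, two consecutive members of $V_0,V_m,\dots,V_{(n+1)m}$ coincide. So there is $s\le nm$ with
$$
V:=V_s=V_{s+1}=\dots=V_{s+m}.
$$

\smallskip\noindent\emph{Proof of (2).}
Consider the differential of the evaluation map $T_s\times\CC^m\to V^m$ at the point $(y,z_{s+1},\dots,z_{s+m})$. For $0\le i<m$, take the subspace spanned by the tangent space of $T_{s+i}$ and by $\partial/\partial z_{s+i+1}$. It maps to zero in the first $i$ factors, and with rank $\dim V$ to the next one. So the differential has rank $m\dim V$. The image of the evaluation map is constructible, and therefore contains a dense Zariski open subset of $V^m$.

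\smallskip\noindent\emph{Proof of (1).}
The codimension of $T_s$ in $T$ is at most $n^2m$. By \eqref{eq:rank}, the $j$-jet at $0$ has rank greater than $(d-1)j+n$ on $T_s$ at $y$. Rank is lower semicontinuous. So for a general point $(y',z)\in T_s\times\CC$, the $j$-jet at $z$ also has rank greater than $(d-1)j+n$ on $T_s$ at $y'$.

The point $h_{y'}(z)$ is general in $V$. Near it, $V$ is smooth and $\sF\cap T_V$ is a subbundle of some rank $d'$. The $j$-jets of germs in $V$ tangent to this subbundle form a manifold of dimension $\dim V+d'j$. Hence $n+d'j>n+(d-1)j$, that is, $d'\ge d$.

\smallskip
By (2), two general points of a K\"ahler resolution of $V$ lie on a rational curve. A compact K\"ahler manifold in which two general points are joined by a chain of curves is projective \cite{Cam81}. So the resolution is projective and rationally connected.

Finally, let $\sF$ be a foliation. Its local first integrals at $f(c)$ are constant on each $h_{y'}$ near $z=0$. So the differential of $T_s\times\CC\to X$ takes values in $\sF$ near $T_s\times\{0\}$. By analytic continuation it does so wherever the map takes values in $X^\circ$. Hence the irreducible variety $V\cap X^\circ$ is tangent to $\sF$, and it lies in the leaf through $f(c)$. \qed

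\subsection{Attributions}\label{sec:att}

The idea of producing rational curves from weighted jets over a curve is due to Guo and Xie \cite{GX26}. Their paper contains the formula for $\hgt(J_k)$ and the passage from a negative curve to a positive line bundle. The harmonic sum goes back to Demailly \cite{Dem11}. Chen and Tseng \cite{CT26} observed that the positivity of the line bundle confines the boundary to the section at infinity. Both papers extend jets by showing that their homogeneous coordinates are polynomials. Proposition~\ref{prop:ext} replaces this step.

That proposition is a finite-order relative of the algebraization theorems of \cite{Har68,Bos01,BM16}. The use of positive currents in place of sections for such theorems is due to Ou \cite{Ou25}. The descent in Lemma~\ref{lem:descent} follows the pattern of criteria for algebraic independence, as in \cite{Phi86}. The cutting argument in Proposition~\ref{prop:cone} is the one behind Zhang's theorem on successive minima \cite{Zha95}, and Lemma~\ref{lem:height} is modelled on estimates for Chow weights, as in \cite{EF02}.

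\section{Proof of Theorem~\ref{thm:sharp}}\label{sec:sharp}

Put $N':=\bigoplus_{i\le d}\sO(\mu_i)$ and $N'':=\bigoplus_{i>d}\sO(\mu_i)$. We construct a quasi-projective variety $U''$, smooth over $\PP^1$, together with a section of normal bundle $N''$, such that a very general fibre contains no non-constant affine line through the section.

This suffices. Let $X$ be a smooth compactification of $U:=N'\times_{\PP^1}U''$, let $Z:=X\setminus U$, let $\sF$ be the foliation by the fibres, and let $C$ be the product of the two sections. For very general $c$, the lines in question lie in the fibre of $N'$, which has dimension $d$.

If $d=r$, take $U''=\PP^1$. Otherwise put $s:=r-d$ and $b:=-\deg N''\ge0$. For large $a$ there is an exact sequence
$$
0\to N''\to\sO(a)^{s+1}\xrightarrow{\ P_1\ }\sO\bigl((s+1)a+b\bigr)\to0 .
$$
Fix $c_0\in\PP^1$, and choose linear coordinates on the fibre over $c_0$ in which $P_1=x_0+\dots+x_s$. For $2\le i\le s+1$, the bundle $\sO((s+1-i)a+b)$ is globally generated. So there are forms $P_i$ of degree $i$ with coefficients in this bundle such that $P:=P_1+\dots+P_{s+1}$ restricts over $c_0$ to
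$$
(1+x_0)\cdots(1+x_s)-1 .
$$
The hypersurface $\{P=0\}$ in the total space of $\sO(a)^{s+1}$ is smooth over $\PP^1$ along the zero section, which has normal bundle $N''$. Let $U''$ be a connected Zariski neighbourhood of this section that is smooth over $\PP^1$.

Fix $e$, and consider the non-constant polynomial maps of degree at most $e$ from $\CC$ to a fibre of $\{P=0\}$ that send $0$ to $0$. Modulo rescaling of the source, they form a closed subset of a weighted projective bundle over $\PP^1$. Its image in $\PP^1$ is closed. The image misses $c_0$, because the fibre over $c_0$ is $(\CC^*)^s$, and so it is finite. The union of these finite sets over all $e$ is countable. \qed

\section{Proof of Corollaries~\ref{cor:ample} and \ref{cor:bb}}\label{sec:cors}

\subsection{Proof of Corollary~\ref{cor:ample}}

Here $d=r$. So the variety $V$ of Theorem~\ref{thm:main} satisfies $\sF_v\subset T_vV$ at its general point, and its ideal is stable under $\sF$ and under all iterated brackets. In case (2) these span $T_X$ at $f(c)$ for general $c$. Hence $V=X$, which proves (2).

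Now let $\sF$ be a foliation. The flows of its local sections preserve $\sF$, and hence the Fitting ideals of $T_X/\sF$. So $X\setminus X^\circ$ carries an admissible structure. A product of stable ideals is stable, and we may therefore assume that $Z\supset X\setminus X^\circ$. For general $c$, the set $V\cap X^\circ$ is a closed analytic subset of dimension $r$ of the connected manifold $\mathcal L_c$. So it equals $\mathcal L_c$. This proves (1) for general $c$.

To treat every $c\in C^\circ$, consider the constructible set of all points $(c,h(z))$ with $(c,h)\in\sH$ and $z\in\CC$. Its general fibre over $C$ is a dense subset of the leaf. So its closure has an irreducible component $\mathcal V\subset C\times X$ whose general fibre is $\overline{\mathcal L_c}$. This component contains the graph of $f$ and is invariant under $\sF$. Its fibre over any $c\in C^\circ$ has dimension $r$ and contains $\mathcal L_c$.

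The variety $\mathcal V$ is smooth at the general point of the graph. So two general points of a resolution are joined by a chain made of two rational curves and the graph. By \cite{Cam81}, $\mathcal V$ is Moishezon, and so are its subvarieties. \qed

\subsection{Proof of Corollary~\ref{cor:bb}}

For general $c$ we have found a non-constant rational curve through $f(c)$ that is tangent to $\sF$ and has area at most $Ae$. Let $c$ tend to a given point $c_0$. A subsequence of these cycles converges to a union of rational curves that contains $f(c_0)$. Tangency to $\sF$ means that $i\vartheta\wedge\bar\vartheta$ has integral zero for every compactly supported $(1,0)$-form $\vartheta$ on $X^\circ$ that annihilates $\sF$. This condition passes to the limit and to its components. \qed

\section{The role of the hypotheses}\label{sec:hyp}

The following examples show that the remaining restrictions in Theorem~\ref{thm:main} are needed.

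\begin{example}
The K\"ahler hypothesis cannot be omitted, even when $\sF_C$ is ample. Let $X$ be the twistor space of a flat four-dimensional torus, which is one of Blanchard's manifolds \cite{Bla56}. It is the quotient of the total space of $\sO_{\PP^1}(1)^2$ by a lattice of sections. The fibres of $X\to\PP^1$ form a regular foliation whose restriction to the zero section is $\sO(1)^2$. Its leaves are complex tori.
\end{example}

\begin{example}
Let $X$ be the ruled surface that compactifies $\sO_{\PP^1}(1)$, let $\sF$ be the ruling, and let $C$ be the zero section. Let $Z$ consist of the section at infinity and one further point $x$, which lies on neither section. No complete curve tangent to $\sF$ avoids $Z$, so one point of each line must be allowed to lie in $Z$. The leaf through $x$ contains no non-constant affine line that avoids $Z$, so finitely many points of $C$ must be excluded.
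\end{example}

Our argument bounds the area of the rational curves only by an exponential function of the area of $C$. It also uses that $\omega$ is K\"ahler along the curve. This leaves two questions open.

\begin{question}\label{q:degree}
Can the rational curve in Corollary~\ref{cor:bb} be chosen with area at most $(r+1)\deg f^*\omega/\deg\sF_C$?
\end{question}

\begin{question}
Does Theorem~\ref{thm:main} hold for every curve in a compact manifold that is only bimeromorphic to a K\"ahler manifold?
\end{question}

\end{document}
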